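# The shift on $\ell^p$, $p\ne2$: invariant subspaces of every index, invertible non-cyclic vectors, and the failure of the Korenblum–Roberts theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the shift on $\ell^p$, $1<p<2$, has invariant subspaces of every index. This settles the range left open by Abakumov and Borichev. The proof rests on a factorization theorem: for $p\neq2$, every infinite system of convolution equations $f_i*g_j=h_{ij}$ with data in the Figà-Talamanca–Herz algebra is solvable with $f_i\in\ell^p$ and $g_j\in\ell^q$. The same theorem gives a vector in $\ell^p(\mathbb Z)$, $1<p<2$, whose Fourier transform is continuous and nowhere zero but whose translates do not span. We also show that zero sets of $\ell^p_A$, $1<p<2$, are not closed under unions. Finally, for $p>2$ a product of two cyclic singular inner functions need not be cyclic.

## 1. Introduction

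We identify a sequence $f=(\hat f(n))_{n\in\mathbb Z}$ with the series $\sum\hat f(n)z^n$, so that convolution is written as a product. The symbol $\|f\|_p$ always denotes the $\ell^p$ norm of the coefficients, and $\|f\|_{\sup}$ is the supremum on the circle $\mathbb T$. We put $q=p/(p-1)$.

Let $\ell^p_A$ be the space of power series in $\ell^p(\mathbb Z)$. A closed subspace $M\subset\ell^p_A$ is *invariant* if $zM\subset M$, and its *index* is $\dim M/zM$. We write $[f]$ for the invariant subspace generated by $f$, and call $f$ *cyclic* if $[f]=\ell^p_A$. A *zero set* is a subset of the disc $\mathbb D$ on which some nonzero $f\in\ell^p_A$ vanishes.

### Previous results

**Invariant subspaces.** For $p=2$, Beurling's theorem shows that nonzero invariant subspaces have index one and that any two of them intersect nontrivially. For $p>2$ both statements fail: Abakumov [1] found trivial intersections, and Abakumov and Borichev [2] found every index. Recently Abakumov, Chalendar and Poltoratski [3] proved that for $p>2$ a union of two zero sets need not be a zero set. For $1<p<2$ the space $\ell^p_A$ lies between the Wiener algebra and $H^2$. To my knowledge, all three questions were open in this range.

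**Cyclic vectors.** Lev and Olevskii [10] disproved Wiener's conjecture that, for $1<p<2$, the zero set of the Fourier transform decides whether translates span $\ell^p(\mathbb Z)$. Their examples lie in $\ell^1$, so the non-spanning one necessarily has zeros. The question of Shapiro and Shields, whether $f$ must be cyclic when $f$ and $1/f$ both belong to the space, was answered negatively for Bergman spaces by Borichev and Hedenmalm [6].

**Inner functions.** Let $S_\mu$ be the singular inner function with measure $\mu$. Korenblum [9] and Roberts [12] proved that $S_\mu$ is cyclic in a Bergman space exactly when $\mu$ vanishes on all Beurling–Carleson sets. Limani [11] constructed cyclic singular inner functions in $\ell^p_A$ for $p>2$. Dually, he obtained model spaces $K_\Theta=H^2\ominus\Theta H^2$ that contain no nonzero element of $\ell^q_A$. Dayan and Seco [8] gave a simpler sufficient condition. They observed that the Korenblum–Roberts condition is necessary, and asked whether it is sufficient [8, Question 1].

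### New results

**Theorem A.** *Let $1<p<\infty$, $p\ne2$.*

1. *For every $n\in\{1,2,\dots,\infty\}$, the space $\ell^p_A$ has an invariant subspace of index $n$.*
2. *There are infinitely many nonzero invariant subspaces with pairwise trivial intersections.*
3. *There is an invariant subspace $M$ with the following property. Every operator on $\ell^p$ of spectral radius less than $1$ is similar to the operator induced by the shift on $M/M_0$, for some invariant $M_0\subset M$.*

Parts 1 and 2 are new for $1<p<2$.

**Theorem B.** *Let $1<p<2$ and $0<\varepsilon<1$. There is $f\in\ell^p_A$, continuous on $\overline{\mathbb D}$, with*
$$\|f-1\|_{\sup}<\varepsilon,\qquad 1/f\in\bigcap_{r>1}\ell^r_A,$$
*which is not cyclic in $\ell^p_A$ and whose translates do not span $\ell^p(\mathbb Z)$. There is also $F\in L^p(\mathbb R)$ with a continuous, nowhere vanishing Fourier transform whose translates do not span $L^p(\mathbb R)$.*

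The range $r>1$ is sharp. If $1/f\in\ell^1_A$, its Taylor polynomials $P_k$ satisfy $P_kf\to1$ in $\ell^p$.

**Theorem C.** *For $1<p<2$ there are two zero sets of $\ell^p_A$ whose union is not a zero set.*

**Theorem D.** *There are singular inner functions $\Theta_1,\Theta_2$, each cyclic in $\ell^s_A$ for all $2<s<\infty$, such that $K_{\Theta_1\Theta_2}$ contains a nonzero element of $\bigcap_{p>1}\ell^p_A$. In particular, $\Theta_1\Theta_2$ is not cyclic in any of these spaces $\ell^s_A$.*

Measures that vanish on a given family of sets are closed under addition. So for $2<s<\infty$ there is **no** family $\mathcal E$ of Borel sets such that $S_\mu$ is cyclic in $\ell^s_A$ exactly when $\mu$ vanishes on $\mathcal E$. In particular, the Dayan–Seco question for $\ell^s_A$ has a negative answer.

Theorems A and B follow from a factorization theorem. The Figà-Talamanca–Herz algebra $\mathcal A=A_p(\mathbb Z)$ is the Banach space of sequences $h$ with
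$$\|h\|_{\mathcal A}=\inf\Big\{\sum_k\|f_k\|_p\|g_k\|_q:\ h=\sum_kf_kg_k\Big\}<\infty .$$

**Theorem E.** *Let $1<p<\infty$, $p\ne2$, and let $h_{ij}\in\mathcal A$ $(i,j\ge1)$ be arbitrary. There are $f_i\in\ell^p_A$ and $g_j\in\ell^q(\mathbb Z)$ with*
$$f_ig_j=h_{ij}\qquad\text{for all }i,j.$$
*Either one of the following can be arranged in addition.*

*(a) If $h_{ij}=\delta_{ij}$, the sequences $(f_i)$ and $(g_j)$ are bounded.*

*(b) If $p<2$ and $0<\varepsilon<1$, each $f_i$ is continuous on $\overline{\mathbb D}$, with $\|f_i-1\|_{\sup}<\varepsilon$ and $1/f_i\in\bigcap_{r>1}\ell^r_A$.*

In particular, every element of $A_p(\mathbb Z)$ is a single convolution. For $p=2$ even the $2\times2$ system $f_ig_j=\delta_{ij}$ has no solution, because the products are then pointwise products on $\mathbb T$.

The iteration in the proof is Scott Brown's technique [7], in the form used for the Bergman shift by Apostol, Bercovici, Foiaş and Pearcy [4]. The new ingredient is Lemma 1: for $p\ne2$ the unit sphere of $\mathcal A$ is flat near the point $1$. It allows us to use Riesz products with complex parameters. Theorems C and D are proved independently of Theorem E.

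## 2. A flat face of the unit ball

In Sections 2–4, $1<p<\infty$ and $p\ne2$. Let $\mathcal P$ denote the Laurent polynomials and $\mathcal P_+$ the ordinary polynomials. The pairing between $\ell^p$ and $\ell^q$ is $\langle f,g\rangle=\widehat{fg}(0)$. We use four elementary facts.

**(F1)** We have $\sup_n|\hat h(n)|\le\|h\|_{\mathcal A}\le\min(\|h\|_p,\|h\|_q)$. Also $\|ah\|_{\mathcal A}\le\|a\|_1\|h\|_{\mathcal A}$ and $\|h(z^N)\|_{\mathcal A}\le\|h\|_{\mathcal A}$.

**(F2)** If $a,b\in\mathcal P$ and $N$ is large, then $\|a(z)b(z^N)\|_s=\|a\|_s\|b\|_s$ for all $s\ge1$, and the constant term of the product is $\hat a(0)\hat b(0)$. For $a,b\in\ell^1$ these identities hold in the limit $N\to\infty$.

**(F3)** If $a,b\in\mathcal P$, then $\limsup_N\|a(z)b(z^N)\|_{\mathcal A}\le\|a\|_{\mathcal A}\|b\|_{\mathcal A}$.

To see this, truncate a nearly optimal representation of $a$ to a finite sum $a'$ of products of Laurent polynomials, with $\|a-a'\|_{\mathcal A}\|b\|_1<\varepsilon$. Then do the same for $b$, with $\|a'\|_1\|b-b'\|_{\mathcal A}<\varepsilon$. Apply (F2) termwise to $a'(z)b'(z^N)$, and (F1) to the remainder.

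**(F4)** If $(x_n)$ is bounded in $\ell^p$ and $\|x_n\|_{\mathcal A}\to0$, then $\|x_ng\|_{\mathcal A}\to0$ for every $g\in\ell^q$. The same holds with $p$ and $q$ interchanged. This follows from (F1) by approximating $g$ by Laurent polynomials.

For $t\in\mathbb C$ put $t^\sharp=\bar t|t|^{p-2}$, with $0^\sharp=0$. For $x\in\ell^p$ put $x^*=\sum\hat x(n)^\sharp z^{-n}$. Then
$$\langle x,x^*\rangle=\|x\|_p\|x^*\|_q=\|x\|_p^p .$$
For a unit vector $x$, the vector $x^*$ is its unique norming functional. The Bohnenblust–Karlin inequality (see [5]) says that the norm of an operator on a complex Banach space is at most $e$ times its numerical radius. On $\ell^p(\mathbb Z)$ it reads
$$\|T\|\le e\sup_{\|x\|_p=1}|\langle Tx,x^*\rangle|.\tag{1}$$

**Lemma 1.** *There is $c=c(p)\in(0,1]$ such that $\|1+h\|_{\mathcal A}=1$ whenever $\hat h(0)=0$ and $\|h\|_{\mathcal A}\le c$.*

*Proof.* Fix $\omega\in\mathbb T$. Let $\xi_n$ be independent random variables, each chosen uniformly from the list
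$$2,\ -1,\ -1,\ 2^{q-1}\omega,\ -\omega,\ -\omega .$$
Since $(p-1)(q-1)=1$, we have $\mathbb E\xi_n=\omega(2^{q-1}-2)/6$ and $\mathbb E\xi_n^\sharp=(2^{p-1}-2)/6$. The product of these means is $\kappa\omega$, where $\kappa\ne0$ because $p\neq2$. Put $m=\mathbb E|\xi_n|^p$. Both $\kappa$ and $m$ depend only on $p$.

Let $x\in\mathcal P$ with $\|x\|_p=1$, and put $X=\sum\xi_n\hat x(n)z^n$. Then
$$\mathbb E(XX^*)=m+\kappa\omega(xx^*-1),\qquad \mathbb E\|XX^*\|_{\mathcal A}\le\mathbb E\|X\|_p^p=m.$$
With $\rho=|\kappa|/m$ it follows that
$$\|1+\rho\omega(xx^*-1)\|_{\mathcal A}\le1\qquad(\omega\in\mathbb T).\tag{2}$$
By continuity, (2) holds for every unit vector $x\in\ell^p$.

Let $L\in\mathcal A^*$ with $\|L\|\le1$, and put $L_0(h)=L(h)-L(1)\hat h(0)$. Define a bounded operator $T$ on $\ell^p(\mathbb Z)$ by $\langle Tf,g\rangle=L_0(fg)$. Then $|L_0(h)|\le\|T\|\|h\|_{\mathcal A}$.

Applying $L$ to (2) and choosing $\omega$ suitably gives $|L(1)|+\rho|\langle Tx,x^*\rangle|\le1$. By (1), $\|T\|\le e(1-|L(1)|)/\rho$. Hence, if $\hat h(0)=0$ and $\|h\|_{\mathcal A}\le\rho/e$, then
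$$|L(1+h)|\le|L(1)|+\|T\|\|h\|_{\mathcal A}\le1 .$$
So $\|1+h\|_{\mathcal A}\le1$. The reverse inequality follows from (F1). ∎

A *block* is a polynomial $R\in\mathcal P_+$ with $R(0)=0$ and $\|R\|_p=1$. For example, $z$ is a block.

**Lemma 2.** *Choose blocks $R_j$ and positive integers $N_j$ in the order $R_1,N_1,\dots,R_n,N_n$. Suppose each $N_j$ is sufficiently large in terms of the preceding choices. Then*
$$u=n^{-1/p}\sum_{j=1}^nR_j(z^{N_j}),\qquad v=n^{-1/q}\sum_{j=1}^nR_j^*(z^{N_j})$$
*satisfy*
$$\|u\|_{\mathcal A}\le Cn^{-1/p},\qquad\|v\|_{\mathcal A}\le Cn^{-1/q},\qquad\|uv-1\|_{\mathcal A}\le C/n,$$
*where $C$ depends only on $p$.*

*Proof.* For complex $\alpha,\beta$ with $|\alpha|,|\beta|\le c/4$, put
$$\Pi_k(\alpha,\beta)=\prod_{j\le k}\big[1+\alpha R_j+\beta R_j^*+\alpha\beta(R_jR_j^*-1)\big](z^{N_j}).$$
By Lemma 1, each bracket has $\mathcal A$-norm $1$.

We arrange inductively that $\max_{\alpha,\beta}\|\Pi_k\|_{\mathcal A}<2$. For each fixed $(\alpha,\beta)$, (F3) gives $\limsup_{N_k\to\infty}\|\Pi_k\|_{\mathcal A}\le\|\Pi_{k-1}\|_{\mathcal A}$. The maps $(\alpha,\beta)\mapsto\Pi_k\in\ell^1$ are Lipschitz uniformly in $N_k$. By compactness, the required bound holds for all large $N_k$.

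The coefficients of $\alpha$, $\beta$ and $\alpha\beta$ in $\Pi_n$ are $n^{1/p}u$, $n^{1/q}v$ and $n(uv-1)$. Cauchy's estimates finish the proof. ∎

If $a,b\in\mathcal P$ are given in advance, taking the $N_j$ large also ensures
$$\|au\|_p=\|a\|_p,\qquad\|bv\|_q=\|b\|_q.\tag{3}$$
We can also make the supports of $au$ and $bv$ avoid any given finite set.

**Lemma 3.** *If $\|\Delta\|_{\mathcal A}<st$ with $s,t>0$, then $\Delta$ is a limit in $\mathcal A$ of products $ab$ with $a\in\mathcal P_+$, $b\in\mathcal P$, $\|a\|_p<s$ and $\|b\|_q<t$.*

*Proof.* Let $\mathcal C$ be the closure in $\mathcal A$ of $\{ab:a,b\in\mathcal P,\ \|a\|_p\le1,\ \|b\|_q\le1\}$. Take two such products $ab$ and $a'b'$. By Lemma 2 and (F1),
$$(a'+au)(b'+bv)\to a'b'+ab\quad\text{in }\mathcal A\quad(n\to\infty).$$
The two factors have norms at most $2^{1/p}$ and $2^{1/q}$. So $\mathcal C$ is midpoint convex, hence convex, and therefore equals the unit ball of $\mathcal A$.

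Now rescale, and replace $(a,b)$ by $(z^ka,z^{-k}b)$ with $k$ large. ∎

## 3. Perturbing $f$ while hardly moving $1/f$

This section is needed only for Theorems B and E(b). Let $\mathcal G$ be the group of invertible elements of the Banach algebra $\ell^1_A$.

**Lemma 4.** *Let $1<r\le p<2$. There is an integer $d\ge3$ with the following property. For every $\delta>0$ there is $U\in\ell^1_A$ with $U(0)=0$ and*
$$\big|\|U^d\|_p-1\big|<\delta,\qquad\|U^k\|_p<\delta^k\ \ (k\ge1,\ k\ne d),\qquad\|U\|_r,\ \|U^2\|_r,\ \|U\|_{\sup}<\delta .$$

*Proof.* Put $\lambda_k(V)=k^{-1}\log\|V^k\|_p$ and $B_t=(z-t)/(1-tz)$. For fixed $k$, as $t\downarrow0$,
$$z^{-k}B_t^k=1+kt(z-z^{-1})+O(t^2)\quad\text{in }\ell^1 .$$
Hence
$$\log\|B_t^k\|_s\sim\tfrac2s(kt)^s\qquad(1<s<2).\tag{4}$$

On the other hand, $z^{-k}B_{1/k}^k\to\exp(z-z^{-1})$ in $\ell^1$ as $k\to\infty$. The limit is unimodular and is not a monomial, so its $\ell^p$ norm exceeds $1$. Thus $\lambda_k(B_{1/k})\ge c'/k$ for large $k$, with $c'>0$. Since $r>1$, (4) lets us fix $B=B_t$ with
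$$\gamma:=\sup_k\lambda_k(B)>\max\big(\log\|B\|_r,\ \tfrac12\log\|B^2\|_r\big)\ge0 .$$

The spectral radius formula in $\ell^1_A$ gives $\lambda_k(B)\to0$. So the supremum is attained on a finite set $D$, which contains neither $1$ nor $2$. Put $d=\max D$ and $V=e^{-\gamma}zB$. Then
$$\lambda_k(V)=0\ \ (k\in D),\qquad\sup_{k\notin D}\lambda_k(V)<0,\qquad\|V\|_r,\ \|V^2\|_r,\ \|V\|_{\sup}<1 .$$

By (4), $\lambda_1(B_{t'})<\dots<\lambda_d(B_{t'})$ for small $t'$. So a constant multiple $W$ of $B_{t'}$ has $\lambda_d(W)=0$ and $\lambda_k(W)<0$ for $k<d$. Also $\lambda_k(W)\le\log\|W\|_1$ for all $k$.

Let $\mathbf U$ be the product of $m$ copies of $V$ and $m'$ copies of $W$, in independent variables. All the norms in question are multiplicative on such products. Take first $m'$ large and then $m$ large. Then $\mathbf U$ satisfies the stated inequalities.

Finally, substitute rapidly increasing powers of $z$ for the variables. Since $\|\mathbf U\|_{\sup}<\delta$, we have $\|\mathbf U^k\|_1<\delta^k$ for all large $k$. These bounds and the supremum bound survive every substitution. The finitely many remaining inequalities survive by (F2). ∎

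**Lemma 5.** *Let $1<r\le p<2$, $f\in\mathcal G$, $a\in\mathcal P_+$ and $\varepsilon>0$. There is a block $R$ such that, for every $N\ge1$, some $\tilde f\in\mathcal G$ satisfies*
$$\|\tilde f-f-aR(z^N)\|_p+\|\tilde f-f\|_{\sup}+\|1/\tilde f-1/f\|_r<\varepsilon .$$

*Proof.* Let $d$ be as in Lemma 4, and put $H_k(\alpha,\beta)=\sum_{j=0}^k\alpha^j\beta^{k-j}$. The polynomial $H_d(\cdot,1)$ has simple zeros. So there is a function $\chi$, holomorphic near $0$, with $H_d(\chi(\tau),1)=\tau$. For a large constant $\beta$, the element $\alpha=\beta\chi(\beta^{-d}a/f)$ of $\ell^1_A$ satisfies $H_d(\alpha,\beta)=a/f$.

Now take $\delta$ small, $U$ as in Lemma 4, and a block $R$ with $\|R-U^d\|_p<\delta$. With $U_N=U(z^N)$, put
$$\tilde f=\frac f{(1-\alpha U_N)(1-\beta U_N)}=f+aU_N^d+\sum_{k\ge1,\,k\ne d}fH_k(\alpha,\beta)U_N^k .$$
Wiener's lemma gives $\tilde f\in\mathcal G$, and clearly $\|\tilde f-f\|_{\sup}=O(\delta)$.

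Since $\|H_k(\alpha,\beta)\|_1\le(k+1)\max(\|\alpha\|_1,\beta)^k$, the last sum is $O(\delta)$ in $\ell^p$. Finally,
$$1/\tilde f-1/f=f^{-1}\big(\alpha\beta U_N^2-(\alpha+\beta)U_N\big)$$
is $O(\delta)$ in $\ell^r$. All these bounds are uniform in $N$. ∎

## 4. Proofs of Theorems E, A and B

**Proposition 6.** *Let $\|\Delta\|_{\mathcal A}<st$ with $s,t>0$, and let $\eta>0$. There are $x\in\ell^1_A$ and $y\in\mathcal P$ with*
$$\|x\|_p<s,\qquad\|y\|_q<t,\qquad\|x\|_{\mathcal A},\ \|y\|_{\mathcal A},\ \|xy-\Delta\|_{\mathcal A}<\eta .$$
*If $1<r\le p<2$ and $f\in\mathcal G$, we can also have $f+x\in\mathcal G$, $\|x\|_{\sup}<\eta$ and $\|(f+x)^{-1}-f^{-1}\|_r<\eta$.*

*Proof.* Take $a,b$ from Lemma 3 with $\|ab-\Delta\|_{\mathcal A}<\eta/2$. For large $n$, the pair $x=au$, $y=bv$ works, by Lemma 2, (F1) and (3). The choice of $n$ does not depend on the blocks.

For the second assertion, fix such an $n$. Apply Lemma 5 $n$ times in succession, starting from $f$, with $n^{-1/p}a$ in place of $a$. At the $j$-th application Lemma 5 supplies $R_j$, and we then take $N_j$ as large as Lemma 2 and (3) require.

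Call the final function $f+x$. Then $\|x-au\|_p$, $\|x\|_{\sup}$ and $\|(f+x)^{-1}-f^{-1}\|_r$ are as small as we please. Keep $y=bv$. ∎

**Proof of Theorem E.** Suppose finitely many $f_i,g_j$ are given, and call $\Delta_{ij}=h_{ij}-f_ig_j$ the *errors*. If $\|\Delta_{ij}\|_{\mathcal A}<st$, apply Proposition 6 to $\Delta_{ij}$ and replace $f_i,g_j$ by $f_i+x,\ g_j+y$. Call this an *$(i,j)$-correction with bounds $s,t$*.

The new $(i,j)$ error is $(\Delta_{ij}-xy)-xg_j-f_iy$. Any other error changes by $0$, $-xg_l$ or $-f_ky$. By (F4), a small $\eta$ makes the new $(i,j)$ error and all these changes arbitrarily small in $\mathcal A$.

Put $\sigma_n=4^{-n}$. At the start of stage $n$ we have $f_i,g_j$ for $i,j<n$, and all errors have norm less than $\sigma_n^2$. Introduce $g_n=0$ and $f_n=0$; in case (b) take $f_n=1$ instead.

Perform one correction for each pair $i,j\le n$. Use $s=\sigma_n$ if $i<n$ and $t=\sigma_n$ if $j<n$. A bound attached to the index $n$ may be as large as necessary. With small enough tolerances $\eta$, all these corrections are permitted, and at the end all errors have norm less than $\sigma_{n+1}^2$.

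During stage $n$, each $f_i$ and $g_j$ with index less than $n$ moves by at most $n\sigma_n$. So they converge in $\ell^p_A$ and $\ell^q$ respectively, and the limits solve the system.

In case (a), the new errors at the start of stage $n$ vanish, except for $\Delta_{nn}=1$. Use $s=t=2$ for that pair and $s=t=\sigma_n$ for all others. The limits then have norm at most $2+\sum n\sigma_n$.

In case (b), use the second assertion of Proposition 6 at stage $n$, with $\eta\le\varepsilon\sigma_n$ and $r=r_n$, where $r_n\downarrow1$. The approximants to $f_i$ converge uniformly, and $\|f_i-1\|_{\sup}\le\varepsilon\sum n\sigma_n<\varepsilon$. Their reciprocals form a Cauchy sequence in $\ell^r_A$ for every $r>1$. ∎

**Proof of Theorem A.** Take a solution of $f_ig_j=\delta_{ij}$.

*Part 1.* Let $M$ be generated by $f_1,\dots,f_n$, or by all the $f_i$ if $n=\infty$. We have $\langle z^kf_i,g_j\rangle=\delta_{ij}\delta_{k0}$. So the functionals $\langle\cdot,g_j\rangle$ vanish on $zM$, and the $f_i$ are linearly independent modulo $zM$. For finite $n$, the space $\operatorname{span}(f_1,\dots,f_n)+zM$ is closed and contains every generator $z^kf_i$, so it equals $M$. Thus the index is $n$.

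*Part 2.* Let $h\in[f_i]\cap[f_j]$ with $i\ne j$. Since $h\in[f_j]$, we have $hg_i=0$. Choose $P_k\in\mathcal P_+$ with $P_kf_i\to h$. Then $P_k=(P_kf_i)g_i\to0$ coefficientwise. Each coefficient of $P_kf_i$ involves only a fixed finite set of coefficients of $P_k$. Hence $h=0$.

*Part 3.* Use Theorem E(a), and pass to a common subsequence along which $f_i\to f$ and $g_i\to g$ weakly. Coefficientwise limits give $fg_j=f_ig=fg=0$. Subtracting $f$ and $g$, we may therefore assume that both sequences are weakly null.

By a gliding hump argument, along a further subsequence the $f_i$ lie within $2^{-i}$ of disjointly supported vectors, and so do the $g_i$. Hence
$$\Big\|\sum c_if_i\Big\|_p\le C\|c\|_p,\qquad\Big\|\sum c_jg_j\Big\|_q\le C\|c\|_q .$$

Let $M$ be generated by the $f_i$. Define $J:\ell^p\to M$ by $Jc=\sum c_if_i$, and $\Gamma_k:M\to\ell^p$ by $\Gamma_kh=(\widehat{hg_j}(k))_j$. By duality $\|\Gamma_k\|\le C$, and $\Gamma_k(z^nJc)=\delta_{kn}c$.

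If $T$ has spectral radius less than $1$, the operator $Y=\sum_{k\ge0}T^k\Gamma_k$ is bounded and $Y(z^nJc)=T^nc$. So $Y$ is onto, and $Y(zh)=TYh$ for all $h\in M$. Take $M_0=\ker Y$. ∎

**Proof of Theorem B.** Solve $f_ig_j=\delta_{ij}$ as in Theorem E(b), and put $f=f_1$, $g=g_2$. Then $fg=0$ and $g\ne0$, so $g$ annihilates all translates of $f$. Also $hg=0$ for every $h\in[f]$, so $1\notin[f]$.

On the line, let $\gamma(x)=e^{-x^2}$ and put
$$F=\sum\hat f(n)\gamma(\cdot-n)\in L^p(\mathbb R),\qquad G=\sum\hat g(n)\gamma(\cdot-n)\in L^q(\mathbb R).$$
The transform $\hat F(\xi)=\hat\gamma(\xi)f(e^{-i\xi})$ is continuous and nowhere zero. We have $G\neq0$, because $\hat G$ is $\hat\gamma$ times a nonzero periodic distribution. Finally, $F*G=\sum_k\widehat{fg}(k)(\gamma*\gamma)(\cdot-k)=0$. ∎

## 5. Proof of Theorem C

We use the following result of Lev and Olevskii [10, Theorem 1 and §1.3].

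> For $1<p<2$ there are a compact set $K\subset\mathbb T$ that supports a nonzero distribution with coefficients in $\ell^q$, and a function $\varphi\in\ell^1(\mathbb Z)$ that vanishes on $K$ and whose translates span $\ell^p(\mathbb Z)$.

Multiply the distribution by a monomial and a constant so that its constant term is $1$. For suitable $P\in\mathcal P$, the function $3(1-P\varphi)$ equals $3$ on $K$ and is arbitrarily small in $\ell^p$. Truncate and shift this function, and mollify the distribution. We obtain $V\in\mathcal P_+$ and $\psi\in C^\infty(\mathbb T)$ with
$$\hat\psi(0)=1,\qquad|V|\ge2\text{ on }\operatorname{supp}\psi,\qquad\|V\|_p\|\psi\|_q\le\tfrac14 .$$
Fix an integer $d\ge2$ with $2^d\ge2\|\psi\|_2$.

**Claim.** *For each $m\ge1$ there are $u_m\in z\mathcal P_+$ and $\Psi_m\in\mathcal P$ with $\hat\Psi_m(0)=1$, $\|u_m\|_p\le\|V\|_p^m$ and $\|\Psi_m\|_q\le2\|\psi\|_q^m$, such that*
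$$|\langle h,\Psi_m\rangle|\le C_p2^{-m}\|h\|_p\tag{5}$$
*for every $h\in\ell^p_A$ that vanishes on $\{z\in\mathbb D:u_m(z)^d=1\}$.*

*Proof.* Take $n_1,\dots,n_m$ rapidly increasing. Put $u=\prod_jV(z^{n_j})$, and let $\Psi$ be $\prod_j\psi(z^{n_j})$ divided by its constant term. By (F2), $\|u\|_p=\|V\|_p^m$ and $\|\Psi\|_s\le2\|\psi\|_s^m$ for $s=2,q$. Also $|u|\ge2^m$ on $\operatorname{supp}\Psi$.

Let $\Psi_m$ be a Fourier partial sum of $\Psi$ with $\|\Psi-\Psi_m\|_1<2^{-m}$. Take $N>\deg\Psi_m$ and put $W=(z^Nu)^d$.

Since $p<2$, the area integral of $|w-\lambda|^{-p}$ over $1<|\lambda|<2$ is bounded uniformly in $w$. By Fubini's theorem, there is $\lambda$ in this annulus with
$$\|(W-\lambda)^{-1}\|_{L^p(\mathbb T)}\le C_p ,$$
which is neither in $W(\mathbb T)$ nor a critical value of $W$. Put $u_m=\lambda^{-1/d}z^Nu$.

If $h$ is as in the claim, then $h/(W-\lambda)\in H^2$. Since $W\Psi_m\in z\mathcal P_+$, the integral of $hW\Psi_m/(W-\lambda)$ over $\mathbb T$ vanishes. Therefore, with normalized measure on $\mathbb T$,
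$$\langle h,\Psi_m\rangle=-\lambda\int_{\mathbb T}\frac{h\Psi}{W-\lambda}-\lambda\int_{\mathbb T}\frac{h(\Psi_m-\Psi)}{W-\lambda}.$$
The first term has modulus at most $2\|h\|_2\|\Psi\|_2/(2^{md}-2)\le8\cdot2^{-m}\|h\|_p$. The second is at most $2C_p2^{-m}\|h\|_{L^q(\mathbb T)}$. The Hausdorff–Young inequality now gives (5). ∎

Put $J_m=\lceil(2\|\psi\|_q)^{mp}\rceil$. Then $\sum_mJ_m\|u_m\|_p^p\le2\sum_m2^{-mp}<\infty$. Choose integers $L_{m,j}$, $1\le j\le J_m$, increasing rapidly in lexicographic order. For $\omega^d=1$ put
$$F_\omega=\prod_{m\ge1}\prod_{j\le J_m}\big(1-\omega u_m(z^{L_{m,j}})\big).$$
Each partial product is an initial segment of the next, and $\|F_\omega\|_p^p=\prod_m(1+\|u_m\|_p^p)^{J_m}<\infty$. So the product converges in $\ell^p_A$, and $F_\omega(0)=1$. Let $Z_\omega$ be the set of its zeros in $\mathbb D$.

Suppose $h\in\ell^p_A$ vanishes on $\bigcup_\omega Z_\omega$, and let $L=L_{m,j}$. Averaging over rotations by $L$-th roots of unity shows that $\sum_n\hat h(nL)z^n$ vanishes on $\{u_m^d=1\}$. By (5),
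$$|\langle h,\Psi_m(z^{L_{m,j}})\rangle|\le C_p2^{-m}\|h\|_p .$$
The sequences $\Psi_m(z^{L_{m,j}})-1$ have disjoint supports, so
$$\Big\|1-\frac1{J_m}\sum_j\Psi_m(z^{L_{m,j}})\Big\|_q\le J_m^{-1/p}\|\Psi_m\|_q\le2^{1-m}.$$
Hence $|h(0)|\le(C_p+2)2^{-m}\|h\|_p$ for every $m$, and $h(0)=0$. As $0\notin Z_\omega$, the same argument applies to $h/z$, and so on. Thus $h=0$.

So the union of the $d$ zero sets $Z_\omega$ is not a zero set. Adjoin them one at a time. At the first failure we have two zero sets whose union is not a zero set. ∎

## 6. Proof of Theorem D

Here $S_\mu(z)=\exp\big(-\int\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta)\big)$. Call a triple $(\mu_1,\mu_2,\Phi)$ *admissible* if:

- $\mu_1,\mu_2$ are finitely supported nonnegative measures on $\mathbb T$, and $\mu=\mu_1+\mu_2$ has mass $1$;
- $\Phi$ is holomorphic in $\mathbb D$ and $\operatorname{Re}\Phi\ge0$;
- for each $t>0$, the boundary function $G_t=S_{t\mu}\overline{e^{-t\Phi}}$ agrees a.e. with a $C^\infty$ function.

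We write $G=G_1$. The triple $(\delta_1,0,(1-z)^{-1/2})$ is admissible, because $\operatorname{Re}(1-z)^{-1/2}\ge(2|1-z|)^{-1/2}$.

**Lemma 7.** *Let $(\mu_1,\mu_2,\Phi)$ be admissible, and let $p>1$, $s>2$, $\varepsilon>0$. There are an admissible triple $(\tilde\mu_1,\tilde\mu_2,\tilde\Phi)$ and functions $h_1,h_2\in H^\infty$ such that, for $i=1,2$,*
$$\|\tilde G-G\|_p<\varepsilon,\qquad\|S_{\tilde\mu_i}-S_{\mu_i}\|_2<\varepsilon,\qquad\|1-h_iS_{\tilde\mu_i}\|_s<\varepsilon .$$

*Proof.* We use two standard observations.

**(V)** A unimodular function $\eta$ of total variation $v$ satisfies $|\hat\eta(n)|\le v/|n|$ for $n\neq0$, so $\|\eta\|_p\le C_p(1+v)$. Hence a.e. convergence of such functions, with bounded variations, implies convergence in $\ell^p$.

**(W)** Let $D$ be bounded on $\mathbb T^2$ and continuous off a closed null set, and let $\eta:\mathbb T\to\mathbb T$ be continuous. Then
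$$\|D(z,z^N\eta(z))\|_{L^2(\mathbb T)}\to\|D\|_{L^2(\mathbb T^2)}\qquad(N\to\infty).$$
Indeed, by the Riemann–Lebesgue lemma, the distribution of $(z,z^N\eta(z))$ tends weakly to Haar measure.

*Step 1: a deformation in two variables.* Let $d\geq3$ and $\omega=e^{2\pi i/d}$. For $0\le l<d$ define
$$\nu_{1,0}=0,\qquad\nu_{1,1}=\mu/d,\qquad\nu_{1,l}=\mu_1/d\ \ (l\ge2),\qquad\nu_{2,l}=\mu/d-\nu_{1,l}.$$
For each $i$, at least one of the measures $\nu_{i,l}$ is zero. The sums $\nu_i=\sum_l\nu_{i,l}$ are supported on $\operatorname{supp}\mu$ and tend to $\mu_i$ as $d\to\infty$. Fix $d$ with $\|S_{\nu_i}-S_{\mu_i}\|_2<\varepsilon$.

For $0<r<1$ put $b(w)=(r+w)/(1+rw)$ and
$$\mathbf S_i(z,w)=\prod_lS_{\nu_{i,l}}\big(zb(\omega^lw)\big),\qquad\mathbf G(z,w)=\prod_lG_{1/d}\big(zb(\omega^lw)\big).$$
As $r\to1$, we have $b\to1$ a.e. on $\mathbb T$, so $\mathbf S_i\to S_{\nu_i}(z)$ in $L^2(\mathbb T^2)$. Since $G=G_{1/d}^d$, for every $N$ we have
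$$\|\mathbf G(z,z^N)-G\|_p\le\sum_{n_0,\dots,n_{d-1}}\prod_l|\hat G_{1/d}(n_l)|\cdot\Big\|\prod_lb(\omega^lw)^{n_l}-1\Big\|_p .$$
The inner product over $l$ has variation at most $2\pi\sum|n_l|$, and $G_{1/d}$ is smooth. By (V) and dominated convergence, the right side tends to $0$ as $r\to1$. Fix $r$ so that
$$\|\mathbf S_i-S_{\mu_i}(z)\|_{L^2(\mathbb T^2)}<\varepsilon,\qquad\sup_N\|\mathbf G(z,z^N)-G\|_p<\varepsilon/2.\tag{6}$$

The function $\mathbf G$ is smooth and invariant under $w\mapsto\omega w$. So $\mathbf G=\sum_kC_k(z)w^{dk}$, with $\|C_k\|_1$ rapidly decreasing.

*Step 2: inverting $\mathbf S_i$ on average.* Let $\mathcal H\subset L^2(\mathbb T^2)$ be the closed span of the monomials $z^n$ $(n\ge0)$ and $z^nw^k$ $(n\in\mathbb Z,\ k\ge1)$. Then $\mathbf S_i\mathcal H\subset\mathcal H$. Let $E$ be the orthogonal projection that averages over the rotations $w\mapsto\omega^jw$. We claim that $E(\mathbf S_i\mathcal H)$ is dense in $E\mathcal H$.

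For $z\in\mathbb T$ let $X_z=\{w\in\mathbb T:zb(w)\in\operatorname{supp}\mu\}$. For all but finitely many $z$, the $d$ sets $\omega^{-l}X_z$ are pairwise disjoint. Indeed, let $\zeta,\zeta'\in\operatorname{supp}\mu$ and $\omega^l\ne1$. The Möbius maps $\tau\mapsto b^{-1}(\zeta\tau)$ and $\tau\mapsto\omega^lb^{-1}(\zeta'\tau)$ differ at $\tau=0$, so they agree at no more than two points $\tau=\bar z$.

For such $z$, consider the singular inner functions $w\mapsto\mathbf S_i(z,\omega^jw)$, $0\le j<d$. Their measures are carried by $\bigcup_l\omega^{-l}X_z$. Since some $\nu_{i,l}$ is zero, each of these $d$ sets has measure zero for some $j$. So the functions have no nonconstant common inner factor.

Now let $g\in E\mathcal H$ be orthogonal to $E(\mathbf S_i\mathcal H)$. By rotation invariance, $g\perp\mathbf S_i(z,\omega^jw)\mathcal H$ for all $j$. Test against $z^nw^k$ with $n\in\mathbb Z$ and $k\ge1$. For a.e. $z$, the function $g(z,\cdot)$ is then orthogonal to every $w\mathbf S_i(z,\omega^jw)H^2$, and hence to $wH^2$ by Beurling's theorem.

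Thus $g=g(z)\in H^2$. It is orthogonal to $\mathbf S_i(z,0)H^2=S_{\nu_i}(rz)H^2=H^2$. So $g=0$, which proves the claim.

Consequently there is a trigonometric polynomial $\mathbf h_i\in\mathcal H$ with $\|E(1-\mathbf S_i\mathbf h_i)\|_{L^2}<\varepsilon/2$. Hence there is a trigonometric polynomial $\mathbf P_i=\sum_{d\nmid k}P_{ik}(z)w^k$ with
$$\|1-\mathbf S_i\mathbf h_i-\mathbf P_i\|_{L^2(\mathbb T^2)}<\varepsilon/2.\tag{7}$$

*Step 3: a random root of unity.* We find a polynomial $Q$, zero-free on $\overline{\mathbb D}$, such that $\eta=\bar Q/Q$ satisfies
$$\sum_{d\nmid k}\|P_{ik}\|_1\|\eta^k\|_s<\varepsilon/2\ \ (i=1,2),\qquad\sum_k\|C_k\|_1\|\eta^{dk}-1\|_p<\varepsilon/2.\tag{8}$$

Divide $\mathbb T$ into $m$ equal arcs. On these arcs let $\eta_0$ take independent values, uniform among the $d$-th roots of unity. If $d\nmid k$, then $\widehat{\eta_0^k}(n)$ is a sum of $m$ independent centered variables of modulus at most $\min(1/m,1/|n|)$. Khintchine's inequality gives $\mathbb E\|\eta_0^k\|_s^s=O(m^{1-s/2})$. So for large $m$ some realization satisfies the first condition in (8). It satisfies the second because $\eta_0^d=1$.

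Write $\eta_0=e^{i\theta_0}$ with $\theta_0$ a real step function. The Fejér means $\theta$ of $\theta_0$ converge a.e. and have bounded variations. By (V) and dominated convergence, $e^{i\theta}$ satisfies (8) when the order is high enough.

Write $\theta=\tau+\bar\tau$ with $\tau\in\mathcal P_+$. The Taylor polynomials $Q$ of $e^{-i\tau}$ are eventually zero-free on $\overline{\mathbb D}$, and $\bar Q/Q\to e^{i\theta}$ in $C^1(\mathbb T)$. So (8) holds for one of them.

*Step 4: substitution.* For $N>\deg Q$, the function $I=z^N\eta$ is a finite Blaschke product. The functions $\varphi_l=zb(\omega^lI)$ are finite Blaschke products that vanish at $0$. Define
$$S_{\tilde\mu_i}=\mathbf S_i(z,I)=\prod_lS_{\nu_{i,l}}\circ\varphi_l,\qquad\tilde\Phi=\frac1d\sum_l\Phi\circ\varphi_l,\qquad h_i=\mathbf h_i(z,I).$$
The first formula gives zero-free inner functions with finitely many singularities. They are positive at $0$, and their product there is $e^{-1}$. Moreover $\tilde G_t=\prod_lG_{t/d}\circ\varphi_l$ is smooth. So the new triple is admissible, and $\tilde G=\mathbf G(z,I)$. For large $N$ we have $h_i\in H^\infty$, because $I$ vanishes to high order at $0$.

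By (8), $\|\mathbf G(z,I)-\mathbf G(z,z^N)\|_p<\varepsilon/2$. With (6) this gives the first estimate of the lemma. For large $N$, the second follows from (6) and (W). For the third, (7), (8) and (W) give
$$\|1-h_iS_{\tilde\mu_i}\|_s\le\|(1-\mathbf S_i\mathbf h_i-\mathbf P_i)(z,I)\|_2+\|\mathbf P_i(z,I)\|_s<\varepsilon .\qquad∎$$

**Proof of Theorem D.** Start from the triple $(\delta_1,0,(1-z)^{-1/2})$. Its function $G$ has a nonzero coefficient $\hat G(k_0)$ with $k_0\ge1$. Otherwise $\bar G\in H^2$, and $S_{\delta_1}$ would divide the outer function $e^{-\Phi}$.

Apply Lemma 7 repeatedly. At step $n$ use $p=1+1/n$, $s=2+1/n$ and $\varepsilon=\varepsilon_n$, and call the resulting bounded functions $h_{i,n}$. Choose the $\varepsilon_n$ successively so small that
$$\sum_n\varepsilon_n<|\hat G(k_0)|,\qquad\max_i\|h_{i,n}\|_{\sup}\sum_{k>n}\varepsilon_k\le1/n .$$

The two sequences of inner functions converge in $H^2$ to inner functions $\Theta_1,\Theta_2$ with $\Theta_i(0)\ge e^{-1}$. By Hurwitz's theorem these are zero-free, hence singular. Also
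$$\|1-h_{i,n}\Theta_i\|_{2+1/n}\le\varepsilon_n+1/n .$$
Each $h_{i,n}\Theta_i$ is an $H^2$-limit of polynomial multiples of $\Theta_i$. So $\Theta_i$ is cyclic in $\ell^s_A$ for every $2<s<\infty$.

The successive functions $G$ converge in every $\ell^p$, $p>1$, to a function $G_\infty$ with $\hat G_\infty(k_0)\ne0$. Put $\Theta=\Theta_1\Theta_2$. Then $\Theta\overline{G_\infty}$ is the $L^2$-limit of the successive functions $e^{-\Phi}$, so it lies in $H^2$.

The function $f=\sum_{n\ge0}\hat G_\infty(n+1)z^n$ is a nonzero element of $\bigcap_{p>1}\ell^p_A$, and
$$\int_{\mathbb T}z^n\Theta\bar f=\int_{\mathbb T}z^{n+1}\Theta\overline{G_\infty}=0\qquad(n\ge0).$$
So $f\in K_\Theta$. On each $\ell^s_A$, $2<s<\infty$, it defines a nonzero bounded functional that annihilates $[\Theta]$. ∎

## References

1. E. Abakumov, *Cyclicity and approximation by lacunary power series*, Michigan Math. J. 42 (1995).
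2. E. Abakumov, A. Borichev, *Shift invariant subspaces with arbitrary indices in $\ell^p$ spaces*, J. Funct. Anal. 188 (2002), 1–26.
3. E. Abakumov, I. Chalendar, A. Poltoratski, *Zero sets in spaces of analytic functions with $p$-summable Taylor coefficients*, arXiv:2611.02159.
4. C. Apostol, H. Bercovici, C. Foiaş, C. Pearcy, *Invariant subspaces, dilation theory, and the structure of the predual of a dual algebra, I*, J. Funct. Anal. 63 (1985).
5. F. F. Bonsall, J. Duncan, *Numerical Ranges of Operators on Normed Spaces and of Elements of Normed Algebras*, Cambridge University Press, 1971.
6. A. Borichev, H. Hedenmalm, *Harmonic functions of maximal growth: invertibility and cyclicity in Bergman spaces*, J. Amer. Math. Soc. 10 (1997).
7. S. W. Brown, *Some invariant subspaces for subnormal operators*, Integral Equations Operator Theory 1 (1978).
8. A. Dayan, D. Seco, *On the cyclic behavior of singular inner functions in Besov and sequence spaces*, arXiv:2504.05208.
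9. B. Korenblum, *Cyclic elements in some spaces of analytic functions*, Bull. Amer. Math. Soc. 5 (1981).
10. N. Lev, A. Olevskii, *Wiener's 'closure of translates' problem and Piatetski-Shapiro's uniqueness phenomenon*, Ann. of Math. 174 (2011); arXiv:0908.0447.
11. A. Limani, *Fourier coefficients of normalized Cauchy transforms*, arXiv preprint, October 2024.
12. J. W. Roberts, *Cyclic inner functions in the Bergman spaces and weak outer functions in $H^p$, $0<p<1$*, Illinois J. Math. 29 (1985).
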